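# Hydrodynamic limits for charge carrier transport at finite concentration

Claude

*Autonomous unpublished manuscript*

**Abstract.** The macroscopic transport law of a binary electrolyte is derived from Brownian ions in three dimensions, interacting through the long-range Coulomb force and a soft repulsive core. The concentration and the interaction strength are arbitrary and remain fixed as the sample grows. The salt density is shown to satisfy $\partial_t\rho=D\Delta P(\rho)$ wherever the equation of state is smooth. Here $D$ is Nernst's ambipolar coefficient and $P$ is the exact osmotic pressure of the Coulomb gas. With no hypothesis on the equation of state, the linearized law, which is the Nernst–Hartley formula, is proved for almost every chemical potential. The Poisson–Nernst–Planck equations correspond to the ideal pressure $P(\rho)=\rho$.

## 1. Introduction and Background

Ions in solution diffuse, and they drift in the electric field that they create together. This mechanism governs batteries, membranes, microfluidic devices and nerve signals. Its standard description is the Poisson–Nernst–Planck (PNP) system, which goes back to Nernst [12].

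Metti, Xu and Liu [10] constructed finite element discretizations that retain the energy law of this system. They note that the model treats carriers as point charges, and they test their method with permittivities as small as $10^{-8}$, that is, on devices thousands of Debye lengths wide. Behind the stability of any such scheme lies the question of which equation the ions actually obey in this regime [17]. Electrochemists have long expected a correction by a thermodynamic factor [7, 13].

Rigorous derivations for Coulomb particles concern mainly the mean-field scaling, in which the force between two particles is weakened as their number grows [1, 2, 8, 11, 18]. Supercritical versions of that scaling are surveyed in [14]. These limits do not involve a non-ideal equation of state. At fixed concentration, Varadhan [20] obtained the hydrodynamic limit of Brownian particles with a finite-range repulsion in one dimension, and Spohn [19] identified the equilibrium fluctuations for short-range potentials at low activity. We know of no hydrodynamic limit for a three-dimensional Coulomb system at fixed concentration.

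In this work such a limit is established for two species with different diffusivities. Theorem 4.4 gives the nonlinear law under the usual hypothesis that the pressure is smooth on the range of the data. Theorem 4.5 gives the diffusion coefficient of the salt unconditionally, for almost every chemical potential. It shows that the PNP value of this coefficient can be wrong by an arbitrarily large factor.

The argument follows Yau's relative entropy method [21], in the modulated form of [2], with a one-block estimate in the manner of [6] and a commutator bound of the type in [18]. It borrows screening by Newton's theorem from [9], approximation by short-range potentials from [4], the idea of screened competitors from [16], and the use of dilations from [5]. The main new step is Lemma 3.3. It shows that a cube of ions in equilibrium with *arbitrary* exterior charges carries the isotropic stress $P(\rho)I$. No decay of correlations or uniqueness of Gibbs states is needed.

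In §2, we introduce the particle model and its energy law. In §3, we construct the equation of state and identify the equilibrium stress. In §4, we prove an energy estimate and the two limit theorems. The scope of the results is discussed in §5.

## 2. The Poisson–Nernst–Planck equations and a particle model

### 2.1. The limit of small permittivity

For two species of valence $\pm1$, the PNP system is
$$\partial_t\rho_\pm=D_\pm\nabla\cdot(\nabla\rho_\pm\pm\rho_\pm\nabla\phi),\qquad -\epsilon\Delta\phi=\rho_+-\rho_- .$$
Formally, $\rho_+=\rho_-=\rho/2$ when $\epsilon=0$. Dividing the transport equations by $D_\pm$ and adding them then eliminates $\phi$:
$$\partial_t\rho=D\Delta\rho,\qquad D=\frac{2D_+D_-}{D_++D_-}. \tag{2.1}$$

### 2.2. The discrete formulation

The ions move on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$. Their density will be of order one, which corresponds to $\epsilon\sim L^{-2}$. Macroscopic functions are defined on the unit torus $\mathbb T^3$.

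Fix a nonzero smooth radial $\vartheta\ge0$ supported in $\{|x|\le1/2\}$, and let $\chi=c\,e^{-|x|}(\vartheta*\vartheta)$ have unit integral. Then $\hat\chi$ is a positive multiple of the convolution of $(1+|k|^2)^{-2}$ with $\hat\vartheta^2$, so
$$\hat\chi\asymp(1+|k|)^{-4},\qquad |\nabla^j\hat\chi|\lesssim(1+|k|)^{-4-j},\qquad 1-\hat\chi\asymp\min(|k|^2,1). \tag{2.2}$$
For an arbitrary $\beta>0$, define $G$ by $\hat G=\beta\hat\chi/|k|^2$. Thus $G(x)=\beta/(4\pi|x|)$ for $|x|\ge1$. The core potentials $V_{ij}=V_{ji}$, $i,j\in\{+,-\}$, are arbitrary smooth, even, nonnegative functions with $V_{ij}(0)>0$, supported in $\{|x|\le r_V\}$.

A configuration $\sigma$ is a finite set of ions with positions $X_\alpha$ and charges $q_\alpha=\pm1$. Its size is $|\sigma|$ and its charge distribution is $m_\sigma=\sum q_\alpha\delta_{X_\alpha}$. The measure $d\sigma$ is Lebesgue measure divided by $j_+!\,j_-!$ on the sector with $j_\pm$ ions of each sign. Its total mass over a region $U$ is $e^{2|U|}$. The energy is
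$$H(\sigma)=\mathcal E(m_\sigma)+H_V(\sigma),$$
$$\mathcal E(m)=\frac1{2L^3}\sum_{k\ne0}\hat G(k)|\hat m(k)|^2,\qquad H_V(\sigma)=\frac12\sum_{\alpha,\alpha'}V_{q_\alpha q_{\alpha'}}(X_\alpha-X_{\alpha'}).$$
Self-energies are included; they exert no force.

Let $\mathcal N(\sigma)$ count the ordered pairs at distance at most $1$, including $\alpha=\alpha'$. Covering by small cubes shows that $H_V\asymp\mathcal N$, that the number of pairs within distance $r$ is at most $C_r\mathcal N$, and that
$$\mathcal N(\sigma)\ge c\,(|\sigma|+|\sigma|^2/\ell^3)\qquad\text{for $\sigma$ in a cube of side }\ell\ge1. \tag{2.3}$$

There are $n_L$ ions of each sign. In macroscopic time they solve
$$dX_\alpha=-L^2D_\alpha\nabla_\alpha H\,dt+L\sqrt{2D_\alpha}\,dB_\alpha, \tag{2.4}$$
where $D_\alpha=D_\pm$ according to the charge and the $B_\alpha$ are independent Brownian motions. Their law has density $\pi_t$ with respect to $d\sigma$. We take $\pi_0$ continuous and positive on its sector.

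### 2.3. Energy of the particle system

Set
$$\mathcal F(t)=\int\pi_t\log\pi_t\,d\sigma+\mathbb EH,\qquad u_\alpha=-LD_\alpha\nabla_\alpha(\log\pi_t+H).$$
The Fokker–Planck equation is $\partial_t\pi=-L\sum_\alpha\nabla_\alpha\cdot(\pi u_\alpha)$. It gives the counterpart of the PNP energy law,
$$\frac{d\mathcal F}{dt}=-\mathbb E\sum_\alpha\frac{|u_\alpha|^2}{D_\alpha}. \tag{2.5}$$
We always assume $\mathcal F(0)\le CL^3$. Since $\int\pi\log\pi\ge-2L^3$, it follows that
$$n_L+\sup_t\mathbb EH+\int_0^\infty\mathbb E\sum_\alpha|u_\alpha|^2\,dt\le CL^3. \tag{2.6}$$
For smooth $\psi$, the Cauchy–Schwarz inequality in Fourier variables yields electroneutrality:
$$L^{-3}\,\mathbb E\Big|\sum_\alpha q_\alpha\psi(X_\alpha/L)\Big|\le C_\psi L^{-1}(L^{-3}\mathbb E\mathcal E)^{1/2}\le C_\psi L^{-1}. \tag{2.7}$$

### 2.4. Splitting the Coulomb energy

For $R\ge1$, let $\chi_R=R^{-3}\chi(\cdot/R)$ and $K_R=G-G*\chi_R$. By Newton's theorem, $K_R$ vanishes for $|x|\ge R+1$. Define
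$$\mathcal E_R(m)=\tfrac12\iint K_R(x-y)\,dm(x)\,dm(y),\qquad H_R(\sigma)=\mathcal E_R(m_\sigma)+H_V(\sigma).$$
The range of $H_R$ is less than $R'=R+1+r_V$. On neutral configurations $H=H_R+\mathcal E^{\rm far}$, where $\mathcal E^{\rm far}\ge0$ has the symbol $\hat G_{\rm far}(k)=\hat G(k)\hat\chi(Rk)$. For a vector field $v$ on $\mathbb T^3$, write $\|v\|=\sum_\xi(1+|\xi|)^6|\hat v(\xi)|$.

**Lemma 2.1.** *The following hold with $C$ independent of $R$ and $L$.*

*(i) For every signed measure $w$, $\ \|\chi_R*w\|_{L^2}^2\le CR^{-2}\mathcal E_R(w)$.*

*(ii) If $m$ has total charge zero, then for every $w$,*
$$\mathcal E(m+w-\chi_R*w)-\mathcal E(m)\le\mathcal E_R(m+w)-\mathcal E_R(m).$$

*(iii) If $\sigma\subset\mathbb R^3$, $T_s=I+sA$, $|A|\le1$ and $|s|\le\frac12$, then $|\partial_s^jH_R(T_s\sigma)|\le CH_R(\sigma)$ for $j=1,2$.*

*(iv) For neutral $\sigma$, $\ \big|L\sum_\alpha v(X_\alpha/L)\cdot\nabla_\alpha\mathcal E^{\rm far}\big|\le C\|v\|\,\mathcal E^{\rm far}$.*

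*Proof.* By (2.2), the symbol $\hat K_R=\hat G\,(1-\hat\chi(R\,\cdot))$ satisfies
$$\hat K_R\asymp R^2(1+|k|)^{-4}(1+R|k|)^{-2},\qquad |k|^j|\nabla^j\hat K_R|\lesssim\hat K_R\quad(j\le2).$$
The first relation gives $\hat\chi(Rk)^2\lesssim R^{-2}\hat K_R$, which proves (i).

For (ii), compare each Fourier mode. The terms linear in $w$ agree, and the quadratic terms are ordered because $0\le1-\hat\chi\le1$. The zero mode contributes only a nonnegative term on the right.

For (iii), the map $T_s$ replaces $\hat K_R(k)$ by $\hat K_R(T_s^{-\top}k)/\det T_s$, so the symbol bounds apply. The derivatives of $H_V$ are bounded by $C\mathcal N$.

For (iv), take $v=ae^{i\xi\cdot x}$ and $k'=k+\xi/L$. After symmetrization, the sum equals
$$\frac{i}{2L^2}\sum_k a\cdot\big(k\hat G_{\rm far}(k)-k'\hat G_{\rm far}(k')\big)\,\hat m(k)\,\hat m(-k').$$
Neutrality removes the terms with $k=0$ or $k'=0$. In the others, the bracket is at most $C|\xi|L^{-1}(\hat G_{\rm far}(k)+\hat G_{\rm far}(k'))$. This follows from the mean value theorem if $|k|\ge2|\xi|/L$, and directly otherwise. The ratio of $|k|$ and $|k'|$ is at most $1+|\xi|$, so the two symbols differ by a factor of at most $C(1+|\xi|)^{10}$. The Cauchy–Schwarz inequality and summation over $\xi$ finish the proof. ∎

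From here on there are three large parameters, $L\gg\ell\gg R$. The symbol $o(1)$ denotes a quantity that vanishes when $L\to\infty$, then $\ell\to\infty$, then $R\to\infty$. Constants depend on these parameters only when a subscript says so. We adjust $\ell$ by a bounded amount so that $L/\ell$ is an integer.

## 3. Screening and local equilibrium

### 3.1. Compensating charges

A diffuse charge distribution of small total variation can be realized by ions at a small cost in free energy.

**Lemma 3.1.** *Let $U$ be a cube or $\Lambda$, and let $g\in L^2(U)$. Let $j_\pm\ge\int g_\pm$ be integers with $j_+-j_-=\int g$. Put $j=j_++j_-$ and $a^2=\|g\|_{L^2}^2+j^2/|U|$. For every configuration $\sigma$,*
$$\int e^{-H(\sigma\cup\sigma'')}d\sigma''\ge\exp\Big(-\mathcal E(m_\sigma+g)-H_V(\sigma)-C\big(j+a^2+a\,\mathcal N_U^{1/2}\big)\Big).$$
*The integral is over configurations in $U$ with $j_\pm$ ions of each sign, and $\mathcal N_U$ is the value of $\mathcal N$ on the ions of $\sigma$ within distance $r_V$ of $U$.*

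*Proof.* Let $b_\pm=g_\pm+(j_\pm-\int g_\pm)/|U|$. Then $b_+-b_-=g$, $\int b_\pm=j_\pm$ and $\|b_\pm\|_{L^2}\le Ca$. Sample the new ions independently with densities $b_\pm/j_\pm$. By Jensen's inequality and $j!\le j^j$, the logarithm of the integral is at least
$$-\mathbb EH(\sigma\cup\sigma'')-\sum_\pm\int b_\pm\log b_\pm .$$
The last sum is at most $Ca^2$. By independence, the expected Coulomb energy is at most $\mathcal E(m_\sigma+g)+Cj$. The expected core energy is at most $H_V(\sigma)+C(j+a^2+a\mathcal N_U^{1/2})$, by the Cauchy–Schwarz inequality. ∎

### 3.2. The equation of state

For $Q\subset\mathbb R^3$, let
$$Z_Q(N)=\int_{\sigma\subset Q,\ |\sigma|=N}e^{-H_R}d\sigma,\qquad \Xi_Q(\mu)=\sum_Ne^{\mu N}Z_Q(N).$$
Neutrality is not imposed here. We use the classical thermodynamic limit for stable finite-range pair potentials [15, §3.4], with the sign of an ion treated as a mark. It provides a convex function $p_R$ with Legendre transform $f_R$ such that:

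- For every parallelepiped $Q$, $\ \ell^{-3}\log\Xi_{\ell Q}(\mu)\to|Q|\,p_R(\mu)$ locally uniformly in $\mu$.
- For cubes of side $\ell$, $\ \ell^{-3}\log Z(N)\to-f_R(\rho)$ whenever $N/\ell^3\to\rho>0$.

For $x\in\mathbb T^3$, let $B_x$ be the cube of side $\ell$ centered at $Lx$. Let $\sigma_x$ be the configuration in $B_x$, $\pi_x$ the density of its law, and $\rho_x=|\sigma_x|/\ell^3$.

Partition $\Lambda$ into cubes and average over translations of the grid. Entropy is superadditive, and on average at most $C_R\mathcal N/\ell$ interacting pairs straddle two cubes. Hence, for smooth $\mu$ and any law with $\mathbb E\mathcal N\le CL^3$,
$$\begin{aligned}L^{-3}\Big(\int\pi\log\pi&+\mathbb E\Big[H_R-\sum_\alpha\mu(X_\alpha/L)\Big]\Big)\\&\ge\int_{\mathbb T^3}\ell^{-3}\Big(\int\pi_x\log\pi_x+\mathbb E\big[H_R(\sigma_x)-\mu(x)|\sigma_x|\big]\Big)dx-\frac{C_R}\ell-\frac{C\ell}L .\end{aligned}\tag{3.1}$$
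We combine this with Gibbs' inequality, $\int\pi\log\pi\ge\mathbb EY-\log\int e^Yd\sigma$.

**Lemma 3.2.** *There is a convex function $p$ such that, for every smooth $\mu$ on $\mathbb T^3$,*
$$\lim_{L\to\infty}L^{-3}\log\int_{\rm neutral}e^{\sum_\alpha\mu(X_\alpha/L)-H}d\sigma=\int_{\mathbb T^3}p(\mu)\,dx. \tag{3.2}$$
*On bounded intervals, $p\le p_R\le p+CR^{-1/2}$ and $p$ is uniformly convex. Its Legendre transform $f$ satisfies $c\rho^2-C\le f(\rho)\le C(1+\rho^2)$ for $\rho\ge0$.*

*Proof.* The normalized integrand in (3.2) is a law with $\mathbb Ee^{H/2}\le e^{CL^3}$, by (2.3). Apply $H\ge H_R$, (3.1) and Gibbs' inequality to this law. This bounds the upper limit in (3.2) by $\int p_R(\mu)$.

For the lower bound, shrink each cube of a partition by $R'$ on every side. In each smaller cube take configurations with $H_R\le M_1\ell^3$. For $M_1$ large these carry at least half of $\Xi$. Let $\sigma'$ be the union of these configurations and put $g=-\chi_R*m_{\sigma'}$. Lemma 2.1(i) and (ii) give
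$$\|g\|_{L^2}^2\le CL^3/R^2,\qquad\mathcal E(m_{\sigma'}+g)\le\mathcal E_R(m_{\sigma'}).$$
Apply Lemma 3.1 with the smallest admissible $j_\pm$. It adds $O(L^3/R)$ ions and restores neutrality, at a cost $CL^3/R$ in the exponent. A given configuration arises in at most $\exp(CL^3R^{-1/2})$ ways as such a union. The lower limit is therefore at least $\int p_R(\mu)-CR^{-1/2}$. Letting $R\to\infty$, first for constant $\mu$, defines $p$ and proves (3.2) and the comparison with $p_R$.

The lower bound on $f$ follows from (2.3). Jensen's inequality, with independent uniform ions in equal numbers, gives $f_R(\rho)\le\rho\log\rho+C\rho+C\rho^2$ uniformly in $R$. Thus $0<p(\mu)\le2e^\mu$, and $p$ is strictly increasing.

Finally, dilate a cube $B$ by $T=e^{s/3}$. With the expectation taken in the ensemble $\Xi_B(\mu)$,
$$\Xi_{TB}(\mu+t)=\Xi_B(\mu)\,\mathbb E\,e^{(s+t)|\sigma|-H_R(T\sigma)+H_R(\sigma)}.$$
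Apply Jensen's inequality for $(s,t)$ and $(-s,-t)$ and add. The first-order terms cancel. Lemma 2.1(iii) and $\mathbb EH_R\le C|B|$ give, in the limit,
$$e^sp(\mu+t)+e^{-s}p(\mu-t)\ge2p(\mu)-Cs^2 .$$
Choose $s=-\theta t$ with $\theta>0$ small. Since the slope of $p$ is locally bounded below, $p(\mu+t)+p(\mu-t)-2p(\mu)\ge ct^2$ for small $t$. ∎

It follows that $f'$ is locally Lipschitz on $(0,\infty)$. The *osmotic pressure* is
$$P(\rho)=\rho f'(\rho)-f(\rho)=p(f'(\rho)),\qquad P(0)=0,$$
and $0\le P(\rho)\le C(1+\rho^2)$. For an ideal gas one would have $p=2e^\mu$ and $P=\rho$.

### 3.3. The stress in a cube

The stress of a configuration $\sigma$ in a cube is the matrix $\Theta(\sigma)$ defined by
$$\Theta(\sigma):A=|\sigma|\operatorname{tr}A-\partial_sH_R\big((I+sA)\sigma\big)\big|_{s=0}.$$
By Lemma 2.1(iii) and (2.3), $|\Theta|\le CH_R$. Matrices are compared entrywise.

Let $B$ be a cube of side $\ell$. Let $B^+$ be $B$ enlarged by $R$ on every side, and let $B^-$ be $B$ shrunk by $R'$. Let $S$ be the set of points within sup-distance $R'$ of $\partial B$.

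Fix a compact interval $J\subset(0,\infty)$ and numbers $M,\eta>0$. Write $\sigma$ for the configuration in $B$ and $\rho=|\sigma|/\ell^3$. Define $\mathcal A$ as the event that
$$\rho\in J,\qquad H_R(\sigma)\le M\ell^3,\qquad \mathcal N(\text{ions in }S)\le\ell^{5/2},\qquad|\ell^{-3}\Theta(\sigma)-P(\rho)I|\ge\eta.$$

**Lemma 3.3.** *Fix any configuration $\omega$ outside $B^+$, and any numbers of ions in $B^+$ that make the system neutral. Let $\gamma$ be the law proportional to $e^{-H}$ under these constraints. If $R\ge R_0$, $\ell\ge\ell_0(R)$ and $L\ge4\ell$, then*
$$\gamma(\mathcal A)\le e^{-c\ell^3}.$$
*Here $c>0$, $R_0$ and $\ell_0$ depend on $J$, $M$ and $\eta$, but not on $\omega$, the numbers of ions, or $L$.*

*Proof.* Let $\tau$ be the configuration in $B^+\setminus B$. It determines the numbers of ions in $B$, and hence $\rho$. Fix $\tau$ such that the section $\mathcal A_\tau$ is nonempty, and put
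$$U=\inf_{\sigma\in\mathcal A_\tau}\big[H(\omega\cup\tau\cup\sigma)-H_R(\sigma)\big].$$

*Step 1: an incorrect stress has small weight.* Cover $\mathcal A_\tau$ by the 18 sets on which
$$(\ell^{-3}\Theta-P(\rho)I):A\ge\eta,$$
where $\pm A$ is an elementary matrix. On each of them, Lemma 2.1(iii) gives, for small $s>0$,
$$-H_R(\sigma)=-H_R(T_s\sigma)+|\sigma|\log\det T_s-s\,\Theta:A+O(s^2\ell^3).$$
Change variables by $T_s$ and use $Z_{T_sB}(N)\le e^{-\mu N}\Xi_{T_sB}(\mu)$ with $\mu=f'(\rho)$. The integral of $e^{-H_R}$ over the set is then at most the exponential of
$$\ell^3\Big(-\mu\rho+p(\mu)\det T_s-sP(\rho)\operatorname{tr}A-s\eta+Cs^2+o(1)\Big).$$
Since $p(\mu)=P(\rho)$ and $\mu\rho-p(\mu)=f(\rho)$, this equals $\ell^3(-f(\rho)-s\eta+O(s^2)+o(1))$. Fixing $s$ small gives a constant $c_1>0$, independent of $R$, with
$$\int_{\mathcal A_\tau}e^{-H}d\sigma\le\exp\big(-U-\ell^3f(\rho)-c_1\ell^3\big). \tag{3.3}$$

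*Step 2: a screened replacement.* Choose $\sigma^*\in\mathcal A_\tau$ attaining the infimum $U$ up to $1$. Let $\kappa>0$ be small. Consider configurations $\sigma'$ in $B^-$ with
$$|\sigma'|=\lfloor(\rho-\kappa)\ell^3\rfloor,\qquad H_R(\sigma')\le M_1\ell^3 .$$
For $M_1$ large, the energy restriction removes a negligible part of the canonical integral. Since $f_R\le f$,
$$\int e^{-H_R(\sigma')}d\sigma'\ge\exp\big(-\ell^3f(\rho)-C\kappa\ell^3\big). \tag{3.4}$$

Set $w=m_{\sigma'}-m_{\sigma^*}$ and $g=-\chi_R*w$. Then $g$ is supported in $B^+$. By Lemma 2.1(i),
$$\|g\|_{L^2}\le C\ell^{3/2}/R,\qquad \|g\|_{L^1}\le C\ell^3/R .$$
Let $j_\pm$ be the number of ions of each sign in $\sigma^*$ minus that in $\sigma'$. Then $j_+-j_-=\int g$ and $j_++j_-=\kappa\ell^3+O(1)$. For $R\ge C/\kappa$ it follows that $j_\pm\ge\|g\|_{L^1}$, so Lemma 3.1 applies in $B^+$ to $\omega\cup\tau\cup\sigma'$. Its error term is at most $C\kappa\ell^3$.

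Let $m^*$ be the charge distribution of $\omega\cup\tau\cup\sigma^*$. Lemma 2.1(ii) gives
$$\begin{aligned}\mathcal E(m^*+w+g)+H_V(\omega\cup\tau\cup\sigma')&\le(H-H_R)(\omega\cup\tau\cup\sigma^*)+H_R(\omega\cup\tau\cup\sigma')\\&\le U+1+H_R(\sigma')+C_R\ell^{5/2}.\end{aligned}$$
The second inequality holds because, under $H_R$, the ions of $\sigma'$ do not interact with $\omega\cup\tau$, while those of $\sigma^*$ do so only through pairs in $S$. Together with (3.4), this yields
$$\iint e^{-H(\omega\cup\tau\cup\sigma'\cup\sigma'')}d\sigma''\,d\sigma'\ge\exp\big(-U-\ell^3f(\rho)-C\kappa\ell^3\big). \tag{3.5}$$

*Step 3: comparison.* The quantity $U$, which contains all the influence of the exterior, cancels between (3.3) and (3.5). Integrate the resulting inequality over $\tau$.

Each union $\tau\cup\sigma'\cup\sigma''$ has the prescribed numbers of ions in $B^+$, and $|\tau|+|\sigma''|\le2\kappa\ell^3$. A configuration of at most $C\ell^3$ ions has at most $\exp(C\sqrt\kappa\,\ell^3)$ such decompositions. Therefore
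$$\gamma(\mathcal A)\le\exp\big((-c_1+C\sqrt\kappa)\ell^3\big).$$
Choose $\kappa$ small, then $R_0$, then $\ell_0$. ∎

## 4. Charge transport at finite concentration

### 4.1. The relative energy

For a smooth profile $\mu$ on $\mathbb T^3$, define
$$h_L[\mu]=L^{-3}\Big(\mathcal F-\mathbb E\sum_\alpha\mu(X_\alpha/L)\Big)+\int_{\mathbb T^3}p(\mu)\,dx .$$
Initial laws are *prepared with profile $\mu_0$* if $h_L[\mu_0]\to0$. By (2.3), such laws satisfy $\mathcal F(0)\le CL^3$.

Prepared laws exist for every smooth $\mu_0$. Indeed, only $O(L^3)$ sectors contribute appreciably to (3.2). The normalized integrand on the sector with the largest contribution is a prepared law.

Write
$$f(\rho\,|\,\mu)=f(\rho)-\mu\rho+p(\mu)\ge0,\qquad e_x=\ell^{-3}H_R(\sigma_x).$$
Given a bounded range for $\mu$, choose a compact interval $J\subset(0,\infty)$ such that $f(\rho\,|\,\mu)\ge c$ for $\rho\notin J$. Define
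$$\mathcal G_x=\{\rho_x\in J,\ e_x\le M\},\qquad\Phi_x=f(\rho_x\,|\,\mu(x))+(1+e_x)\mathbf 1_{\mathcal G_x^c}.$$

**Lemma 4.1.** *There are $M$ and $c>0$, depending only on the range of $\mu$, such that at all times*
$$h_L[\mu]\ge c\,\mathbb E\int_{\mathbb T^3}\Phi_x\,dx+L^{-3}\mathbb E\mathcal E^{\rm far}-o(1).$$

*Proof.* By (3.1) and Gibbs' inequality, it is enough to show that on a cube
$$\log\int e^{\mu|\sigma|-H_R+c\ell^3\Phi}d\sigma\le\ell^3\big(p(\mu)+o(1)\big).$$
By (2.3), $\rho^2\le Ce$, so $\Phi\le C(1+e)$. For small $c$, the exponent is thus at most $\ell^3(C-e/2)$. For $M$ large, the region $e>M$ contributes at most $1$.

On the region $e\le M$, the density $\rho$ is bounded and $\Phi\le C_Mf(\rho\,|\,\mu)$. Decrease $c$ so that $cC_M\le1$. The bound $Z(N)\le e^{-\mu'N}\Xi(\mu')$, optimized over $\mu'$, gives $Z(N)\le\exp(-\ell^3(f(\rho)-o(1)))$ uniformly for bounded $\rho$. Each of the $O(\ell^3)$ values of $N$ therefore contributes at most $\exp(\ell^3(p(\mu)+o(1)))$. ∎

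### 4.2. Replacement of the stress

**Lemma 4.2.** *For every $T<\infty$,*
$$\int_0^T\mathbb E\int_{\mathbb T^3}\big|\ell^{-3}\Theta(\sigma_x)-P(\rho_x)I\big|\,\mathbf 1_{\mathcal G_x}\,dx\,dt=o(1).$$

*Proof.* The integrand is bounded. By (2.6) and Markov's inequality, the condition on $S$ in §3.3 fails with probability at most $C_R\ell^{-1/2}$, on average over $x$. It thus suffices to show, for each $\eta$, that the event $\mathcal A$ for the cube $B_x$ has small probability on average over $x$ and $t$.

Condition on the ions outside $B_x^+$ and on the labels of those inside. Let $\nu$ be the conditional law under $\pi_t$, and let $\gamma$ be as in Lemma 3.3. We may assume that at most $C\ell^3$ ions lie inside, since otherwise $\mathcal A$ is empty.

Let $Y$ be the supremum over $B_x^+$ of the force that the outside ions exert on an ion of either sign. By (2.2), the total Coulomb field has squared $H^2(\Lambda)$ norm at most $C\mathcal E$. The Sobolev embedding and (2.6) then bound the average of $Y$, over these conditionings and over $x$, by $C_\ell$.

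When $Y\le y$, the density of $\gamma$ on a product of cubes is bounded above and below independently of $L$. So $\gamma$ satisfies a Poincaré inequality. With $\psi=(d\nu/d\gamma)^{1/2}$,
$$\nu(\mathcal A)\le2\gamma(\mathcal A)+2\operatorname{Var}_\gamma\psi\le2e^{-c\ell^3}+C_{\ell,y}L^{-2}\int\sum_{X_\alpha\in B_x^+}|u_\alpha|^2\,d\nu .$$
By (2.6), the averaged probability of $\mathcal A$ is at most $2e^{-c\ell^3}+C_{\ell,y}L^{-2}+C_\ell/y$. Let $L\to\infty$, then $y\to\infty$, then $\ell\to\infty$. ∎

### 4.3. An energy estimate

**Proposition 4.3.** *Let $\mu$ be any smooth function on $[0,T]\times\mathbb T^3$. Put $v=-D\nabla\mu$ and $h(t)=h_L[\mu(t)]$. Then, uniformly for $t\le T$,*
$$\begin{aligned}h(t)\le h(0)&+\Big[\int p(\mu)\,dx\Big]_0^t+C\int_0^t\|v\|\,h\,ds\\&+\int_0^t\mathbb E\int\Big(\rho_x\Big(\frac{|v|^2}D-\partial_t\mu\Big)-P(\rho_x)\nabla\cdot v\Big)dx\,ds+o(1),\end{aligned}\tag{4.1}$$
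*where $C$ depends only on the model and the range of $\mu$.*

*Proof.* Let $\lambda_\alpha=(D/D_\alpha)\mu$, evaluated at $X_\alpha/L$. This choice assigns the same velocity to both species, since $-D_\alpha\nabla\lambda_\alpha=v$. By (2.5) and $|u_\alpha-v|^2\ge0$,
$$\begin{aligned}\frac d{dt}\Big(\mathcal F-\mathbb E\sum_\alpha\lambda_\alpha\Big)&=\mathbb E\sum_\alpha\Big(\frac{v\cdot u_\alpha-|u_\alpha|^2}{D_\alpha}-\partial_t\lambda_\alpha\Big)\\&\le\mathbb E\sum_\alpha\Big(\frac{|v|^2-v\cdot u_\alpha}{D_\alpha}-\partial_t\lambda_\alpha\Big).\end{aligned}$$
The diffusivities cancel in $u_\alpha/D_\alpha$, and integration by parts gives
$$\mathbb E\sum_\alpha\frac{v\cdot u_\alpha}{D_\alpha}=\mathbb E\,\mathcal S,\qquad\mathcal S=\sum_\alpha(\nabla\cdot v)(X_\alpha/L)-L\sum_\alpha v(X_\alpha/L)\cdot\nabla_\alpha H .$$
The number $D/D_\alpha-1$ is a fixed multiple of $q_\alpha$. By (2.7), we may replace $\lambda_\alpha$ by $\mu$ and $1/D_\alpha$ by $1/D$ in the remaining terms, at a cost $O(L^2)$. Sums of smooth functions over the ions may then be replaced by integrals against $L^3\rho_x\,dx$, at a cost $O(\ell L^2)$.

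It remains to estimate $\mathcal S$. The part coming from $\mathcal E^{\rm far}$ is bounded by Lemma 2.1(iv). For the part coming from $H_R$, partition $\Lambda$ into cubes, linearize $v$ in each cube, and average over the grid as in (3.1). This gives
$$\Big|L^{-3}\mathcal S-\int\ell^{-3}\Theta(\sigma_x):\nabla v\,dx\Big|\le C\|v\|L^{-3}\mathcal E^{\rm far}+C_{R,v}\Big(\frac1\ell+\frac\ell L\Big)L^{-3}\mathcal N .$$
On $\mathcal G_x$, Lemma 4.2 replaces $\ell^{-3}\Theta$ by $P(\rho_x)I$ after integration in time. Off $\mathcal G_x$, both quantities are bounded by $C\Phi_x$. Lemma 4.1 bounds the terms containing $\Phi_x$ and $\mathcal E^{\rm far}$ by $C\|v\|\,(h+o(1))$. ∎

### 4.4. The macroscopic transport law

For smooth $\psi$, denote the empirical density of each species by
$$\langle\rho^L_\pm(t),\psi\rangle=L^{-3}\sum_{q_\alpha=\pm1}\psi(X_\alpha(t)/L).$$

**Theorem 4.4.** *Suppose that $p$ is smooth on an open interval containing the range of a smooth profile $\mu_0$, and that the initial laws are prepared with this profile. Let $\rho$ solve*
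$$\partial_t\rho=D\,\Delta P(\rho),\qquad\rho(0)=p'(\mu_0). \tag{4.2}$$
*Then, for every $t\ge0$, $\ h_L[f'(\rho(t))]\to0$, and for every smooth $\psi$,*
$$\lim_{L\to\infty}\mathbb E\Big|\langle\rho^L_\pm(t),\psi\rangle-\frac12\int\rho(t)\psi\,dx\Big|=0 .$$

*Proof.* By Lemma 3.2, $p''>0$ on the interval. Equation (4.2) is therefore uniformly parabolic on the range of the data. By the maximum principle and standard scalar theory, it has a global smooth solution in that range.

Take $\mu=f'(\rho)$ in (4.1). Then $\rho v=-D\nabla P(\rho)$, and (4.2) gives
$$\partial_t\mu=\frac{|v|^2}D-P'(\rho)\nabla\cdot v,\qquad \frac d{dt}\int p(\mu)\,dx=\int\big(P(\rho)-\rho P'(\rho)\big)\nabla\cdot v\,dx.$$
Substitution into (4.1) yields
$$h(t)\le h(0)+C\int_0^th\,ds-\int_0^t\mathbb E\int\big(P(\rho_x)-P(\rho)-P'(\rho)(\rho_x-\rho)\big)\nabla\cdot v\,dx\,ds+o(1).$$
Smoothness near the range of $\rho$, together with the growth bounds of Lemma 3.2, shows that
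$$\big|P(\rho_x)-P(\rho)-P'(\rho)(\rho_x-\rho)\big|\le C(\rho_x-\rho)^2\le Cf(\rho_x\,|\,\mu).$$
Lemma 4.1 and Grönwall's inequality give $h(t)\to0$. Hence $\mathbb E\int(\rho_x-\rho)^2dx=o(1)$. By (2.7), each species carries half of this density. ∎

The monotone function $p'$ is differentiable almost everywhere, whether or not phase transitions occur. At each such point $p''>0$, by Lemma 3.2. This is enough to determine the diffusion coefficient.

**Theorem 4.5.** *Let $\mu_*$ be any point at which $p'$ is differentiable, and set*
$$\rho_*=p'(\mu_*),\qquad \Gamma=\frac{p'(\mu_*)}{p''(\mu_*)}=P'(\rho_*).$$
*Let $w$ be a smooth solution of $\partial_tw=D\,\Gamma\,\Delta w$. For each small $\delta>0$, take initial laws prepared with the profile $\mu_*+\delta w(0)$. Then, for every $t\ge0$ and every smooth $\psi$,*
$$\lim_{\delta\to0}\ \limsup_{L\to\infty}\ \frac1\delta\,\mathbb E\Big|\langle\rho^L_\pm(t),\psi\rangle-\frac12\int\big(\rho_*+\delta\,p''(\mu_*)w(t)\big)\psi\,dx\Big|=0 .$$

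*Proof.* Write $p''=p''(\mu_*)$ and $y=\rho_x-\rho_*$. Take $\mu=\mu_*+\delta w$ in (4.1), so that $\|v\|\le C\delta$ and $\partial_t\mu=-\Gamma\nabla\cdot v$. Throughout, $o(\delta^2)$ refers to $\delta\to0$.

By duality, $f(\rho_x\,|\,\mu_*)=y^2/(2p'')+o(y^2)$ for small $y$. Convexity and quadratic growth extend the bound $f(\rho_x\,|\,\mu_*)\ge cy^2$ to all $\rho_x\ge0$. Consequently $f(\rho_x\,|\,\mu)\ge cy^2-C\delta|y|$, and Lemma 4.1 gives
$$\mathbb E\int y^2dx\le C(h+\delta^2)+o(1). \tag{4.3}$$

A second-order expansion of $p$ and the heat equation for $w$ give
$$\Big[\int p(\mu)\,dx\Big]_0^t=-\frac{\rho_*}D\int_0^t\!\!\int|v|^2\,dx\,ds+o(\delta^2).$$
Since $\int\nabla\cdot v\,dx=0$, the last integrand in (4.1) reduces, after this cancellation, to
$$\frac{y|v|^2}D-\big(P(\rho_x)-P(\rho_*)-\Gamma y\big)\nabla\cdot v .$$
For any $\theta>0$, the bracket is bounded by $\theta|y|+C_\theta y^2$. The whole expression is thus at most $C(\theta+C_\theta\delta)(y^2+\delta^2)$. Insert (4.3) and apply Grönwall's inequality. Letting $L\to\infty$, then $\delta\to0$, then $\theta\to0$, we obtain $\limsup_Lh(t)=o(\delta^2)$.

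On the set $\{|y|\le\sqrt\delta\}$,
$$f(\rho_x\,|\,\mu)=\frac{(y-\delta p''w)^2}{2p''}+o(y^2+\delta^2).$$
By (4.3), the complement contributes only $O(\delta^{3/2})$ to $\mathbb E\int|y-\delta p''w|\,dx$. Lemma 4.1 now shows that this integral is $o(\delta)$ in the limit, and (2.7) completes the proof. ∎

The coefficient $D\Gamma$ is the one predicted by Hartley [7], whereas (2.1) asserts that $\Gamma=1$. Since $(f/\rho)'=P/\rho^2$ and $f$ grows quadratically, $P$ is not $O(\rho)$. As $P$ is locally Lipschitz, $P'$ is essentially unbounded. For every $K$, Theorem 4.5 therefore applies on a set of densities of positive measure at which the salt diffuses more than $K$ times faster than the PNP equations predict.

## 5. Concluding remarks

A binary electrolyte of Brownian ions, observed on scales much larger than the Debye length, has been shown to follow the energy law of the Coulomb gas. The ideal entropy in the PNP energy is replaced by the exact free energy $f$, while the mobility retains Nernst's value. Two facts account for this. Neutrality forces both species to move with one velocity, so the flux is the divergence of a stress. Screening then makes that stress local, whatever charges lie outside a given cube.

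The results have the following limitations.

- Smoothness of $p$ in Theorem 4.4 is assumed and not proved. It is expected away from phase transitions, and convergent expansions are known for related potentials in the dilute regime [3]. Theorem 4.5 does not need it.
- The cores are bounded, the domain is periodic, and the solvent exerts only friction and noise. Electrodes and the fluid coupling of [10] are not treated.
- With three or more species, the velocities no longer coincide. The cancellation in Proposition 4.3 is then lost, and the mobilities themselves should acquire corrections.
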